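# The Sample Complexity of Multi-Item Revenue Maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n$ bidders with independent bounded values for $m$ items, we show that $\tilde O(nm/\varepsilon^2)$ samples suffice to obtain the optimal revenue up to normalized error $\varepsilon$, with an exactly Bayesian incentive compatible mechanism. The bound holds under every downward-closed feasibility constraint and is tight in the worst case up to logarithmic factors. For one unit-demand buyer it improves $\tilde O(m/\varepsilon^4)$ to $\tilde\Theta(m/\varepsilon^2)$. For several bidders, exact incentive compatibility was previously obtained only with exponentially many samples. We also show that $\tilde O(m^3/\varepsilon^{3.5})$ pricing queries suffice for one buyer.

## 1. Introduction

Paes Leme, Sivan, Teng and Worah [1] ask how little data a seller needs to maximize revenue. They compare samples with pricing queries for one item. With several items, even the sample complexity has remained open. We determine it.

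### Model

There are $n$ bidders and $m$ items; put $d=nm$. The values $v_{ij}\in[0,1]$ are independent, with unknown joint law $F=\prod F_{ij}$. A *sample* is a draw from $F$. We write $|x|$ for the $\ell_1$ norm.

The feasible allocations form a known compact, convex, downward-closed set $X\subseteq[0,1]^{n\times m}$. Lotteries are identified with their means. Bidder $i$ has utility $v_i\cdot x_i-p_i$. Fix $K\ge1$ such that $|x|\le K$ on $X$. For example:

- additive bidders have $K=m$;
- unit-demand bidders have $K=\min(n,m)$;
- a single-item auction has $K=1$.

Let $\mathrm{OPT}(F)$ be the supremum revenue of randomized, Bayesian incentive compatible (BIC), interim individually rational (IR) mechanisms designed with full knowledge of $F$.

A mechanism that uses samples is BIC if truthful bidding maximizes each bidder's expected utility. The expectation is over the other bidders' values and the mechanism's private randomness, which includes samples drawn when it is run. This is the model used for exact BIC reductions with sample access [2, 3, 4].

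### Previous results

For single-item auctions, Guo, Huang and Zhang [5] proved that the sample complexity is $\tilde\Theta(n/\varepsilon^2)$. Their argument uses revenue monotonicity, which fails with several items.

Gonczarowski and Weinberg [6] gave the first polynomial bound for near-optimal multi-item auctions. Two problems remained.

1. **The rate.** The best bounds for one buyer are due to Guo, Huang, Tang and Zhang [7]. They are $\tilde O(m/\varepsilon^4)$ for a unit-demand buyer with error $\varepsilon$, and $\tilde O(m^2/\varepsilon^4)$ for an additive buyer with error $\varepsilon m$. Finding the tight rate is posed as an open problem in [6, 7]. Teng and Wang [8] obtained $\tilde\Theta(m/\varepsilon^2)$ for a unit-demand buyer against the weaker benchmark of the best item pricing.

2. **Exact incentives.** For several bidders, the auction in [6] is only approximately BIC. The known conversions to exact BIC use a number of samples exponential in $m$ [4, 9]. The main open problem of [6] asks whether polynomially many suffice, "even with additive bidders." Maheshwari [10] obtained a polynomial bound for the related welfare problem, for additive bidders with smooth distributions.

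### New results

**Theorem 1.** For every $X$ and all $\varepsilon,\delta\in(0,1/2)$, there is a mechanism using
$$O\Big(\frac{nm}{\varepsilon^2}\log^4\frac{nm}{\varepsilon\delta}\Big)$$
samples, split into training samples and private run-time samples, with the following properties.

- For every $F$ and every realization of the training samples, it is exactly BIC and ex-post IR, and its payments are nonnegative.
- With probability at least $1-\delta$ over the training samples, its expected revenue is at least $\mathrm{OPT}(F)-\varepsilon K$.

For $n=1$ there are no run-time samples, and the mechanism is a finite menu of lotteries.

Taking $\delta=\varepsilon$ gives loss at most $2\varepsilon K$ in expectation over all samples. This rate is optimal.

**Theorem 2.** Let $n,m\ge1$, let $\varepsilon$ be below an absolute constant, and put $K=\min\{n,\lceil\log_2(1/\varepsilon)\rceil\}$. Consider
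$$X=\{x\ge0:\ |x_i|\le1\text{ for all }i,\ |x|\le K\}.$$
A mechanism that, for every $F$, is BIC and interim IR and has expected revenue at least $\mathrm{OPT}(F)-\varepsilon K$ needs $\Omega(nm/(\varepsilon K)^2)$ samples. In particular, one unit-demand buyer requires $\Omega(m/\varepsilon^2)$ samples.

An IR, $\eta$-BIC auction earns at most $\mathrm{OPT}(F)+2n\sqrt{m\eta}$ ([9], as stated in [6]). Theorem 1 therefore answers the open problem of [6] affirmatively for additive bidders, and for every environment in our model.

A *pricing query* names an item and a price, and reveals only whether a fresh value for that item is at least the price [1, 8].

**Theorem 3.** For one buyer and any $X$, $\tilde O(m^3/\varepsilon^{3.5})$ nonadaptive pricing queries suffice to find, with high probability, a truthful IR mechanism with revenue at least $\mathrm{OPT}(F)-\varepsilon K$.

Combining the distribution learner of [1] with the usual rounding argument gives exponent $6$. Finding a near-optimal price for one item already takes $\Omega(\varepsilon^{-3})$ queries [1].

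As in [6], our results are information-theoretic. We do not settle the query exponent, the dependence on $m$ for additive bidders specifically, or the dominant-strategy version of the multi-bidder problem.

### The two ideas

The standard tool for robustness is a small discount on all prices, an argument attributed to Nisan [11]. It loses a square root, which is the source of the exponent $4$. We also use it in reverse: *no discount can improve an optimal menu*. This forces the profit of an optimal menu to vary little between nearby types, at every scale. A martingale decomposition then gives the $\varepsilon^{-2}$ rate, simultaneously for all production costs the seller might have.

That uniformity lets us handle many bidders. We hide each bidder among sampled replicas, as in [2, 3], and sell *interim allocations* to them one at a time. This is a dynamic program whose steps are single-buyer problems with opportunity costs.

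## 2. Preliminaries

Let $\alpha$ be a power of two with $\varepsilon/26<\alpha\le\varepsilon/13$. With $N$ training samples, set
$$R=\log_2\frac1{\alpha^2},\quad \beta=\frac1N\ln\frac{8d}{\alpha^4\delta},\quad \gamma=9\beta,\quad \Lambda=2+\ln N,\quad \kappa=m\gamma\Lambda .$$
We can choose $N=O(d\alpha^{-2}\log^4(d/(\alpha\delta)))$ so that
$$\kappa\le\frac{\alpha^2}{16R^2n}.\tag{1}$$

Sections 2 and 3 concern one bidder.

A *market* $(Y,c)$ consists of a compact set $Y\subseteq\{x\in[0,1]^m:|x|\le K\}$ containing $0$, and a lower semicontinuous cost $c:Y\to[0,\infty)$ with $c(0)=0$. Write $c_t(x)=c(x)+t|x|$.

An *option* $o=(x,p)$ gives type $v$ the utility $U(v,o)=v\cdot x-p$. A *rule* assigns each type an option $o(v)=(x(v),p(v))\in Y\times[0,K]$ such that
$$U(v,o(v))\ge\max\{0,U(v,o(z))\}\quad\text{for all types }v,z.\tag{2}$$

For a finitely supported $P$, let $\mathrm{Prof}(P,c)$ be the maximum of $\mathbb E_P[p-c(x)]$ over rules on its support. The set $Y$ is implicit. The maximum exists by compactness and semicontinuity.

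The profit $g(v)=p(v)-c(x(v))$ of an optimal rule is nonnegative. Otherwise we could delete the options with negative profit and let the affected types choose again, allowing $(0,0)$. Hence
$$0\le g(v)\le p(v)\le|x(v)|\le K.\tag{3}$$

The discount argument takes the following form.

**Lemma 1.** Let $s$ be a real function on a set $M$ of options. Suppose that, over $M$, the option $o'=(x',p')$ maximizes $U(v',\cdot)$ and $o=(x,p)$ maximizes $U(v,\cdot)+\alpha s(\cdot)$. Then
$$s(o)\ge s(o')-(v-v')\cdot(x-x')/\alpha .$$

*Proof.* Add $U(v,o)+\alpha s(o)\ge U(v,o')+\alpha s(o')$ and $U(v',o')\ge U(v',o)$. ∎

Call product distributions $P,Q$ on $[0,1]^m$ *close* if, for every $j$:

- $P_j$ and $Q_j$ have the same support, contained in $\alpha^2\mathbb Z$;
- every atom has mass at least $1/N$ under both;
- $(P_j(I)-Q_j(I))^2\le\gamma\min\{P_j(I),Q_j(I)\}$ for every interval $I$.

This relation is symmetric.

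## 3. Optimal menus generalize

### 3.1 Smoothness at every scale

Let $P,Q$ be close. On the support of $P_j$ define
$$S_j(a)=P_j([a,1]),\qquad \psi_j(a)=a+\ln(1/S_j(a))\in[0,\Lambda-1].$$
For $1\le r\le R$ and $w=2^{-r}$, partition this support according to the value of $\lfloor\psi_j/w\rfloor$. Call the parts *level-$r$ cells*.

The cells are intervals of the support, and there are at most $\Lambda2^r$ of them. The partitions are nested, and the level-$R$ cells are singletons. A cell $I$ with least point $a_I$ and greatest point $b_I$ satisfies
$$b_I-a_I\le w,\qquad P_j(I\setminus\{b_I\})\le(e^w-1)S_j(b_I)\le2wS_j(b_I).\tag{4}$$

Let $\mathcal F_r$ be the $\sigma$-field generated by the level-$r$ cells of all coordinates, and let $\mathcal F_0$ be trivial.

**Lemma 2.** Take an optimal rule for $P$ in any market. Let $g$ be its profit, $A=\mathbb E_P|x|$, and $g_r=\mathbb E_P[g\mid\mathcal F_r]$. Then
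$$\mathbb E_P(g-g_r)^2\le4\cdot2^{-r}KA\qquad(0\le r\le R).$$

*Proof.* For $r=0$ use (3). Let $r\ge1$ and $w=2^{-r}$. Draw $v,v'\sim P$ in the same product cell, independently given that cell. Define
$$\mathrm{reg}(v,z)=U(v,o(v))-U(v,o(z))\ge0 .$$

*Step 1: the regret of imitating $v'$ is of second order.* By exchangeability,
$$\mathbb E\,\mathrm{reg}(v,v')=\sum_j\mathbb E[(v_j-v'_j)\,x_j(v)].$$
Fix $j$ and condition on $v_{-j}$, which is independent of $(v_j,v'_j)$. The function $\xi(a)=x_j(a,v_{-j})$ is nonnegative, and it is nondecreasing by (2). The conditional expectation of the $j$-th term is
$$\sum_I\ \sum_{a<b\text{ in }I}\frac{P_j(a)P_j(b)}{P_j(I)}(b-a)(\xi(b)-\xi(a)).$$
By (4), this is at most
$$2w^2\sum_I S_j(b_I)\,(\xi(b_I)-\xi(a_I))\le2w^2\,\mathbb E_{P_j}\xi .$$
The last inequality follows by averaging $\xi(a)\ge\sum_{I:\,b_I\le a}(\xi(b_I)-\xi(a_I))$ over $a$. Summing over $j$ gives
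$$\mathbb E\,\mathrm{reg}(v,v')\le2w^2A.\tag{5}$$

*Step 2: use optimality.* Lower the price of each option $o(z)$ by $wg(z)$. Type $v$ now selects some $z^*$ maximizing $U(v,o(z))+wg(z)$. Put $g^*(v)=g(z^*)$. This defines a rule with profit $(1-w)g^*$. Since the original rule is optimal and $w\le1/2$,
$$\mathbb E[g^*-g]\le\frac{w}{1-w}\,\mathbb Eg\le2wA.\tag{6}$$

Because $U(v,o(z^*))\le U(v,o(v))$, we have $g^*(v)\ge g(z)-\mathrm{reg}(v,z)/w$ for every $z$. Taking $z=v$ and $z=v'$ yields
$$(g(v')-g(v))_+\le g^*(v)-g(v)+\mathrm{reg}(v,v')/w .$$
By (5) and (6), the right side has mean at most $4wA$. Finally, by (3),
$$\mathbb E(g-g_r)^2=\mathbb E\big[(g(v')-g(v))_+^2\big]\le4wKA.\qquad∎$$

### 3.2 Changing the distribution

**Lemma 3.** Let $P,Q$ be close and let $(Y,c)$ be a market. Every optimal rule for $P$ with cost $c_\alpha$ satisfies
$$\mathbb E_Q[p-c(x)]\ge\mathrm{Prof}(P,c_\alpha)-\alpha K/n .$$

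*Proof.* Put $g=p-c_\alpha(x)$, $A=\mathbb E_P|x|$ and $A'=\mathbb E_Q|x|$. Let $L=dQ/dP$ and $L_r=\mathbb E_P[L\mid\mathcal F_r]$. Norms below are in $L^2(P)$.

By independence, closeness, and $\kappa2^r\le1$,
$$\|L_r-1\|^2=\prod_j\Big(1+\sum_{I}\frac{(Q_j(I)-P_j(I))^2}{P_j(I)}\Big)-1\le e^{\kappa2^r}-1\le2\kappa2^r,$$
where $I$ ranges over level-$r$ cells.

Martingale increments are orthogonal, and $L_R=L$, $g_R=g$. Lemma 2 and (1) therefore give
$$
\begin{aligned}
|\mathbb E_Qg-\mathbb E_Pg|
&=\Big|\sum_{r=1}^R\mathbb E_P[(L_r-L_{r-1})(g_r-g_{r-1})]\Big|\\
&\le\sum_{r=1}^R\|L_r-1\|\,\|g-g_{r-1}\|\\
&\le4R\sqrt{\kappa KA}\ \le\ \alpha\sqrt{KA/n}\ \le\ \frac\alpha2\Big(A+\frac Kn\Big).
\end{aligned}
$$

Cauchy–Schwarz also gives $A-A'\le\|L-1\|\sqrt{KA}\le A/2+\kappa2^RK$. Hence $A\le2A'+K/n$, and
$$\mathbb E_Q[p-c(x)]=\mathbb E_Qg+\alpha A'\ge\mathbb E_Pg-\alpha K/n.\qquad∎$$

### 3.3 Constructing a close distribution

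Fix a bidder and omit her index. Round each value $v_j$ down to $\bar v_j\in\alpha^2\mathbb Z$. Let $\bar F_j$ be the law of $\bar v_j$, and let $\hat F_j$ be its empirical law on the training samples.

Scan the grid upward, closing a block as soon as its $\hat F_j$-mass reaches $4\beta$. The point that closes a block is its *representative*. Attach any leftover points to the last block. Let $\rho_j$ map each grid point to the representative of its block.

Let $P_j$ and $Q_j$ be the images of $\hat F_j$ and $\bar F_j$ under $\rho_j$. The seller knows $P=\prod P_j$. For a true type $v$, the rounded type $z=(\rho_j(\bar v_j))_j$ has law $Q=\prod Q_j$. Put $D=|\bar v-z|$. For all $x,x'\in[0,1]^m$,
$$(v-z)\cdot(x-x')\le\alpha^2|x|+D.\tag{7}$$

**Lemma 4.** With probability at least $1-\delta$, for every bidder, $P$ and $Q$ are close and $\mathbb ED\le\alpha^2/n$.

*Proof.* Let $\hat q$ be the empirical frequency of an event of probability $q$. The Chernoff bound gives $\Pr[\mathrm{KL}(\hat q\|q)>\beta]\le2e^{-N\beta}$, and $\mathrm{KL}(\hat q\|q)\ge(\sqrt{\hat q}-\sqrt q)^2$. Each of the $d$ coordinates has at most $4\alpha^{-4}$ grid intervals. So with probability at least $1-\delta$, all of them satisfy
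$$\Big|\sqrt{\hat F_j(I)}-\sqrt{\bar F_j(I)}\Big|\le\sqrt\beta.\tag{8}$$

Assume (8). Every block has empirical mass at least $4\beta$, and hence true mass at least $\beta\ge1/N$. The preimage of an interval under $\rho_j$ is an interval made of whole blocks. If it is nonempty, the two square roots in (8) are within a factor of two. Multiplying (8) by their sum and squaring proves closeness with $\gamma=9\beta$.

Each maximal run of non-representative grid points has empirical mass below $4\beta$, and hence true mass at most $9\beta$. Its points move by at most the length of the gap containing it, where gaps are delimited by the representatives and by $0,1$. These lengths sum to at most one. Thus $\mathbb ED\le m\gamma\le\alpha^2/n$. ∎

Call this the *good event*.

For any market $(Y,c)$, define the **learned menu** as follows. Take an optimal rule for $P$ with cost $c_\alpha$. Replace each of its options $(x,p)$ by
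$$\big(x,\ p-\alpha(p-c(x))\big),$$
and add $(0,0)$. This is a finite menu with nonnegative prices.

**Proposition 5.** On the good event, the following hold for every bidder and every market $(Y,c)$. Expectations are over the bidder's true type $v$.

(a) If $(\hat x,\hat p)$ is a utility-maximizing choice from the learned menu, then
$$\mathbb E\big[\hat p-c(\hat x)+2\alpha|\hat x|\big]\ge\mathrm{Prof}(P,c_\alpha)-2\alpha K/n .$$

(b) If $o^*(v)=(x^*(v),p^*(v))\in[0,1]^m\times\mathbb R$ satisfies (2) on the true types, then
$$\mathrm{Prof}(P,c_\alpha)\ge\mathbb E\big[\mathbf 1_{\{x^*\in Y\}}\,(p^*-c(x^*)-4\alpha|x^*|)\big]-2\alpha K/n .$$

*Proof.* (a) Let $s(x,p)=p-c(x)$. By (3), $0\le s\le|x|$ on the options of the optimal rule. Let $o$ be the undiscounted version of the option chosen by $v$, and let $o(z)$ be the option that the optimal rule assigns to her rounded type. Lemma 1 and (7) give
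$$\hat p-c(\hat x)=(1-\alpha)s(o)\ge s(o(z))-2\alpha|\hat x|-D/\alpha .$$
Take expectations and apply Lemmas 3 and 4.

(b) Now let $s(x,p)=p-c_{2\alpha}(x)$. Call $v$ *retained* if $x^*(v)\in Y$ and $s(o^*(v))\ge0$. Let $M$ be the closure of the set consisting of $(0,0)$ and the options of retained types. Then $M$ is compact, and $s$ is nonnegative and upper semicontinuous on $M$.

Give each $z$ in the support of $Q$ an option $o(z)\in M$ maximizing $U(z,\cdot)+\alpha s(\cdot)$, with its price lowered by $\alpha s(o(z))$. This is a rule whose profit under $c_{2\alpha}$ is $(1-\alpha)s(o(z))\ge0$.

If $v$ is retained and rounds to $z$, then Lemma 1, (7) and $s(o^*(v))\le|x^*(v)|$ give
$$(1-\alpha)s(o(z))\ge s(o^*(v))-2\alpha|x^*(v)|-D/\alpha .$$
The same inequality is trivial when $x^*(v)\in Y$ and $s(o^*(v))<0$. So $\mathrm{Prof}(Q,c_{2\alpha})$ is at least the expectation in (b) minus $\alpha K/n$.

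Finally, apply Lemma 3 to the market $(Y,c_\alpha)$ with $P$ and $Q$ exchanged. It gives $\mathrm{Prof}(P,c_\alpha)\ge\mathrm{Prof}(Q,c_{2\alpha})-\alpha K/n$. ∎

## 4. Proof of Theorem 1

Fix the training samples, and let $P^i$ be the distribution constructed for bidder $i$. If $n=1$, put $T=1$. Otherwise choose $T=O(d\alpha^{-2}\log(d/\alpha))$ such that
$$dT\,e^{-\alpha^2T/d}\le\alpha/n.\tag{9}$$

### 4.1 A dynamic program

Give each bidder $T$ *slots*. An array $y=(y_{i,t})_{i\le n,\,t\le T}$ of vectors in $[0,1]^m$ is *implementable* if there is a map $a:[T]^n\to X$ such that, for uniformly random $\tau\in[T]^n$,
$$\mathbb E[a_i(\tau)\mid\tau_i=t]=y_{i,t}\quad\text{for all }i,t.\tag{10}$$
The implementable arrays form a compact set. This set is downward closed, because we may scale $a_{ij}(\tau)$ by a factor in $[0,1]$ depending on $(i,j,\tau_i)$. Every implementable array satisfies
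$$|y_{i,t}|\le K,\qquad\sum_{i,t}|y_{i,t}|\le TK.\tag{11}$$

Order the $nT$ slots in any fixed way. A *history* is an assignment of vectors to an initial segment of the slots that becomes implementable when padded with zeros. For an incomplete history $H$, let $Y_H$ be the set of $x$ such that $(H,x)$ is a history. It is compact and contains $0$.

Set $V(H)=0$ for complete histories. If the next slot after $H$ belongs to bidder $i$, set
$$V(H)=\max\ \mathbb E_{z\sim P^i}\big[p(z)-\alpha|x(z)|+V(H,x(z))\big],$$
where the maximum is over rules with allocations in $Y_H$.

By backward induction, $V$ is bounded and upper semicontinuous, and the maximum is attained. Indeed, the admissible pairs of a history and a rule form a compact set, on which the objective is upper semicontinuous. The same induction shows that $V$ is coordinatewise nonincreasing, since decreasing $H$ enlarges $Y_H$.

Therefore
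$$c^H(x)=V(H,0)-V(H,x)$$
defines a market $(Y_H,c^H)$. Writing $\Pi(H)=\mathrm{Prof}(P^i,c^H_\alpha)$, we have $V(H)=V(H,0)+\Pi(H)$.

Let $(y_1,\dots,y_{nT})$ be any complete history, and let $H_\ell=(y_1,\dots,y_{\ell-1})$. Telescoping gives
$$V(\varnothing)=\sum_{\ell=1}^{nT}\big[\Pi(H_\ell)+c^{H_\ell}(y_\ell)\big].\tag{12}$$

### 4.2 The mechanism

1. Privately draw a uniform $\tau\in[T]^n$. Put bidder $i$'s bid $b_i$ in slot $(i,\tau_i)$. Fill her other $T-1$ slots with fresh samples of her type.
2. Process the slots in order. At history $H$, the type in the current slot chooses its favorite option from the learned menu for $(Y_H,c^H)$, with fixed tie-breaking. Record the choice $(y_{i,t},p_{i,t})$ and append $y_{i,t}$ to the history.
3. The final array $y$ is implementable by construction. Choose a map $a$ satisfying (10), as a function of $y$ alone. Allocate $a(\tau)$ and charge bidder $i$
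$$p_{i,\tau_i}\,\frac{b_i\cdot a_i(\tau)}{b_i\cdot y_{i,\tau_i}}.$$

Each menu contains $(0,0)$, so $0\le p_{i,\tau_i}\le b_i\cdot y_{i,\tau_i}$. If the denominator is zero, we charge zero. Payments are thus nonnegative and ex-post IR. Only finitely many histories are reachable, since the menus are finite. The mechanism uses $N+T-1$ samples.

**Exact incentive compatibility.** Fix any bid of bidder $i$, and let the others bid truthfully. The slots of each other bidder then contain i.i.d. types, wherever her real bid was placed. So $\tau_{-i}$ is uniform conditional on $\tau_i$ and on the types in all slots.

By (10), bidder $i$'s conditional expected allocation is exactly $y_{i,\tau_i}$, and her conditional expected payment is exactly $p_{i,\tau_i}$. The menu at her slot depends only on earlier slots, and so does not depend on her bid. A truthful bid selects her favorite option from it. Hence the mechanism is BIC, whatever the training samples were.

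### 4.3 Revenue

Assume the good event. Under truthful bidding, all slot types are independent and are independent of $\tau$. The revenue is therefore $\mathrm{Rev}=\frac1T\mathbb E\sum_\ell p_\ell$.

Apply Proposition 5(a) conditionally on each $H_\ell$, and sum using (11) and (12). The cost terms cancel, leaving
$$\mathrm{Rev}\ge V(\varnothing)/T-4\alpha K.\tag{13}$$

Now take any BIC, interim IR mechanism for $F$. Let $a^*(v)\in X$ be its allocation, $(\pi_i,r_i)$ its interim allocations and payments, and $W\le K$ its revenue. The scaled maps
$$(x_i^*,p_i^*)=(1-\alpha)^2(\pi_i,r_i)$$
satisfy (2). Draw an independent true type $v_i^t$ for every slot.

**Claim.** The array $(x^*_i(v_i^t))_{i,t}$ is implementable with probability at least $1-\alpha/n$.

*Proof.* For $n=1$ it is always implementable. Let $n\ge2$ and put $\bar x_{ij}=\max_{x\in X}x_{ij}$. Downward closure and convexity give $\bar x/d\in X$. Write $v^\tau=(v_i^{\tau_i})_i$ and
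$$\hat\pi_{i,t}=\mathbb E_\tau[a^*_i(v^\tau)\mid\tau_i=t].$$

Fix $i,t,j$ with $\bar x_{ij}>0$, and condition on $v_i^t$. Put $Z=(\hat\pi_{i,t})_j/\bar x_{ij}$ and $\mu=\pi_{ij}(v_i^t)/\bar x_{ij}$. Group the vectors $\tau_{-i}$ into orbits under simultaneous cyclic shifts. Each orbit indexes $T$ independent opponent profiles. Thus $Z$ is an average of empirical means, each of $T$ i.i.d. variables in $[0,1]$ with mean $\mu$.

As in Hoeffding's argument for U-statistics, Jensen's inequality gives
$$\mathbb Ee^{-\alpha TZ}\le e^{-T\mu(1-e^{-\alpha})}\le e^{-\alpha(1-\alpha)T\mu}.$$
So $\Pr[Z<(1-\alpha)\mu-\alpha/d]\le e^{-\alpha^2T/d}$. By (9), with probability at least $1-\alpha/n$,
$$\hat\pi_{i,t}\ge(1-\alpha)\pi_i(v_i^t)-\alpha\bar x_i/d\quad\text{for all }i,t.$$
In that case, the map $a(\tau)=(1-\alpha)a^*(v^\tau)+\alpha\bar x/d\in X$ implements an array dominating $((1-\alpha)^2\pi_i(v_i^t))_{i,t}$. Downward closure proves the claim. ∎

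Build a random history by giving each slot the option $(x_i^*(v_i^t),p_i^*(v_i^t))$ if its allocation lies in the current $Y_H$, and $(0,0)$ otherwise. Let $q_\ell$ be the resulting payments. On the event of the claim, no option is refused. Each refusal loses at most $K$, so
$$\frac1T\,\mathbb E\sum_\ell q_\ell\ge(1-\alpha)^2W-nK\cdot\frac\alpha n\ge W-3\alpha K .$$

Apply Proposition 5(b) conditionally along this history, and sum using (11) and (12). This gives
$$V(\varnothing)/T\ge\frac1T\,\mathbb E\sum_\ell q_\ell-6\alpha K\ge W-9\alpha K .$$
Taking the supremum over $W$ and using (13), we obtain $\mathrm{Rev}\ge\mathrm{OPT}(F)-13\alpha K\ge\mathrm{OPT}(F)-\varepsilon K$. ∎

## 5. Proof of Theorem 2

We use values in $\{0,\frac12,1\}$, as does the item-pricing lower bound of [8]. Here we must control all randomized mechanisms.

**The instances.** Put $\lambda=1/100$, $q=\lambda/d$ and $\Delta=4800\,\varepsilon K$. For small $\varepsilon$ we have $\Delta\le1/10$. By the intermediate value theorem, some $f\in[\frac12-\lambda,\frac12]$ satisfies
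$$(1-f)(1-q)^{m-1}=f(1-qf)^{m-1}.\tag{14}$$
Choose independent uniform signs $\theta_{ij}$. Under $F^\theta$, let
$$\Pr[v_{ij}=1]=h_{ij}=q(f-\theta_{ij}\Delta),\qquad\Pr[v_{ij}=\tfrac12]=q-h_{ij},$$
and let $v_{ij}=0$ otherwise.

**An upper bound for every mechanism.** For nonempty $S\subseteq[m]$, let $y_i(S)\in[0,1]$ be the interim probability that bidder $i$, reporting $\frac12\mathbf 1_S$, receives an item in $S$. By IR this type pays at most $y_i(S)/2$.

A type whose set of value-$1$ items is $S$ gets utility at least $y_i(S)/2$ by imitating it. She therefore pays at most $1-y_i(S)/2$. The zero type pays at most zero. Hence
$$\mathrm{Rev}\le\sum_i\Big(\Pr[\exists j:v_{ij}=1]+\frac12\sum_{S\ne\varnothing}y_i(S)\,C_i(S)\Big),\tag{15}$$
where
$$C_i(S)=(1-q)^{m-|S|}\prod_{j\in S}(q-h_{ij})-\prod_{j\in S}h_{ij}\prod_{j\notin S}(1-h_{ij}).$$

At $\Delta=0$, equation (14) gives $C_i(S)=0$ for singletons. It also gives $C_i(S)\ge0$ for larger sets: adding an item multiplies the first term by $q(1-f)/(1-q)$ and the second by the smaller factor $qf/(1-qf)$.

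Differentiating in $\Delta$ and using $mq\le\lambda$, we get
$$|C_i(\{j\})-2q\Delta\theta_{ij}|\le3\lambda q\Delta,\qquad C_i(S)\ge-3|S|q^{|S|}\Delta\quad(|S|\ge2).$$
Moreover, $\sum_i\sum_{|S|\ge2}3|S|q^{|S|}\le3\lambda(e^\lambda-1)\le6\lambda^2$. Write $y_{ij}=y_i(\{j\})$ and
$$B_\theta=\sum_i\Big(\Pr[\exists j:v_{ij}=1]+\frac12\sum_{|S|\ge2}C_i(S)\Big).$$
Then every BIC, interim IR mechanism for $F^\theta$ satisfies
$$\mathrm{Rev}\le B_\theta+q\Delta\sum_{i,j}\theta_{ij}y_{ij}+\tfrac92\lambda^2\Delta.\tag{16}$$

**A seller who knows $\theta$.** Let $t_{ij}=1$ if $\theta_{ij}=1$, and $t_{ij}=\frac12$ otherwise. Besides the null option, offer bidder $i$:

- a fair lottery over any two distinct items, at price $\frac12$;
- item $j$ with probability $t_{ij}$, at price $t_{ij}/2$;
- item $j$ with certainty, at price $1-t_{ij}/2$.

A type with at least two $1$s takes a lottery over two of them, for the maximum possible utility $\frac12$. A type with a single $1$, at $j$, takes item $j$ with certainty. This gives her $t_{ij}/2\ge\frac14$, while two-item lotteries give at most $\frac14$. A type $\frac12\mathbf 1_S$ has maximum utility zero. She takes a lottery within $S$ if $|S|\ge2$, and the second kind of option if $|S|=1$.

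These choices attain (15) with $y_{ij}=t_{ij}$ and with $y_i(S)=1$ for $|S|\ge2$.

To respect the constraint $|x|\le K$, offer a bidder her menu only if fewer than $K$ other bidders report nonzero vectors. This preserves truthfulness. It loses nothing if $K=n$, and at most $\lambda^{K+1}\le\varepsilon$ otherwise. Since $\mathbb E[\theta_{ij}t_{ij}]=\frac14$,
$$\mathbb E_\theta\mathrm{OPT}(F^\theta)\ge\mathbb E_\theta B_\theta+\tfrac14\lambda\Delta-\tfrac32\lambda^2\Delta-\varepsilon.\tag{17}$$

**A seller with $N\le1/(144q\Delta^2)$ samples.** The quantity $y_{ij}$ depends on $\theta_{ij}$ only through the samples of $v_{ij}$. Since $f\pm\Delta\in[\frac13,\frac23]$, the two possible laws of these samples have KL divergence at most $18Nq\Delta^2\le\frac18$. By Pinsker's inequality their total variation distance is at most $\frac14$. Thus $\mathbb E_\theta[\theta_{ij}y_{ij}]\le\frac18$.

By (16) and (17), the average revenue loss is at least
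$$\lambda\Delta\big(\tfrac18-6\lambda\big)-\varepsilon\ge\frac{\Delta}{1600}-\varepsilon\ge2\varepsilon K .$$
So loss at most $\varepsilon K$ on every instance requires $N>1/(144q\Delta^2)=\Omega(d/(\varepsilon K)^2)$. ∎

## 6. Proof of Theorem 3

In this section choose $\alpha=h^2=\Theta(\varepsilon)$, with $\alpha\le\varepsilon/4$ and $1/h$ an integer. It suffices to consider compact menus $M\subseteq X\times[0,K]$ containing $(0,0)$.

**Smoothing the payment.** Define
$$u_t(v)=\max_{(x,p)\in M}(v\cdot x-tp),\qquad f_M(v)=\frac{u_{1-\alpha}(v)-u_1(v)}{\alpha}\in[0,K].$$
If $v$ buys at price $p$ from $M$, then $u_{1-\alpha}(v)\ge u_1(v)+\alpha p$. Hence $\sup_M\mathbb E_Ff_M\ge\mathrm{OPT}(F)$.

Conversely, offer $M$ with all prices multiplied by a uniformly random $t\in[1-\alpha,1]$. This is truthful and IR. For almost every $t$, the chosen option has list price $-\partial_tu_t(v)$. The revenue is therefore at least $(1-\alpha)\mathbb E_Ff_M$.

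**The queries.** Query each item at $N$ independent uniform prices in $[0,1]$. The probability that a query has its price in an interval $I$ and results in a sale is
$$\mu_{F_j}(I)=\int_I\Pr[v_j\ge a]\,da ,$$
which is at most the length of $I$.

Consider the intervals of length at most $h$ with endpoints in $\frac1N\mathbb Z$. By Bernstein's inequality and a union bound, with probability $1-\delta$ all their empirical frequencies are accurate to $O(\sqrt{hJ/N}+J/N)$, where $J=\ln(mN/\delta)$.

Choose any distributions $G_j$ consistent with the observations to this accuracy. Rounding the endpoints of an interval inward adds error at most $2/N$. So for $N=\tilde O(m^2\alpha^{-7/2})$,
$$|\mu_{F_j}(I)-\mu_{G_j}(I)|\le\zeta:=\frac{\alpha^2}{5m}\quad\text{for every interval $I$ of length at most }h.\tag{18}$$

**Uniform accuracy.** Fix all coordinates except $v_j$, and let $\phi$ be $f_M$ as a function of $v_j$. Each $u_t$ is convex in $v_j$ with slopes in $[0,1]$. So $\phi'$ has total variation at most $2/\alpha$.

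Split $[0,1]$ into $1/h$ blocks of length $h$. If $\phi'$ has variation $\omega_B$ on a block $B$, then $|\phi'|\le K/h+\omega_B$ there. Integrating by parts on each block and using (18),
$$
|\mathbb E_{F_j}\phi-\mathbb E_{G_j}\phi|=\Big|\int\phi'\,d(\mu_{F_j}-\mu_{G_j})\Big|
\le\zeta\sum_B\Big(\frac Kh+2\omega_B\Big)\le\frac{5K\zeta}{\alpha}=\frac{\alpha K}{m}.
$$
Replacing the marginals one at a time gives $|\mathbb E_Ff_M-\mathbb E_Gf_M|\le\alpha K$ for every $M$, where $G=\prod G_j$.

Choose $M$ maximizing $\mathbb E_Gf_M$ to within $\alpha K$, and apply the random discount. Its revenue is at least $(1-\alpha)(\mathrm{OPT}(F)-3\alpha K)\ge\mathrm{OPT}(F)-\varepsilon K$. The number of queries is $mN=\tilde O(m^3/\varepsilon^{3.5})$. ∎
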